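\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Extensive chaos in random neural networks on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1988 Sompolinsky, Crisanti, and Sommers conjectured that above a critical gain the number of positive Lyapunov exponents of a random neural network is proportional to its size. We prove this for the noiseless continuous-time model at every supercritical gain, in the limit where the size tends to infinity before the time does. The proof covers convergent families of dense deterministic and random graphs whose limit is bounded away from zero. The transition point is $\zeta^{-1/2}$, where $\zeta$ is the principal eigenvalue of the kernel operator of the graph limit. Above it, the mean field growth rate of perturbations is positive and is the upper edge of the bulk of the Lyapunov spectrum. The fraction of exponents within $\epsilon$ of this edge is at least of order $\epsilon$. We do not assume that the activity becomes stationary.
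\end{abstract}

\section{Introduction}

Large networks with random asymmetric connections generate irregular activity without external noise. This mechanism is used to explain the variability of cortical activity and to design recurrent networks for computation (see the references in \cite{EWA}). A basic question is how many degrees of freedom take part in the instability. Chaos is called \emph{extensive} if the number of positive Lyapunov exponents is proportional to the size of the system. In spatially extended systems one expects this because distant regions are almost independent \cite{Rue}. A densely connected network has no distant regions, so that reasoning does not apply to it.

The standard model is due to Sompolinsky, Crisanti, and Sommers (SCS) \cite{SCS}:
\begin{equation}\label{SCS}
\dot x_i=-x_i+\frac g{\sqrt n}\sum_{j=1}^n Z_{ij}\phi(x_j),\qquad i\in[n]:=\{1,\dots,n\}.
\end{equation}
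Here the $Z_{ij}$ are independent standard Gaussian variables, $\phi=\tanh$, and $g>0$ is the gain. SCS let $n\to\infty$, selected a stationary solution of the resulting mean field equation, and found that its perturbations grow exponentially for $g>1$ (see \cite{CS} for details). They also conjectured that the number of positive exponents is then proportional to $n$.

Engelken, Wolf, and Abbott \cite{EWA} confirmed this numerically. Recently Clark \cite{Cla} derived the full Lyapunov spectrum by the cavity method, with extensivity as a consequence. Wang and Dai \cite{WD} developed a parallel mean field theory of the finite-time and stationary spectra. These two works are the closest to ours. They use the methods of theoretical physics, and we know of no mathematical proof of the conjecture. Rigorous results are available for the mean field limit on bounded time intervals \cite{BG,MS,CT} and for the spectrum of products of independent matrices \cite{New}. Two obstacles separate them from the conjecture. The mean field dynamics is not known to become stationary, and the Jacobians of \eqref{SCS} at all times contain the same matrix $Z$.

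We treat the more general model
\begin{equation}\label{net}
\dot x=-x+J\phi(x),\qquad J_{ij}=g\sqrt{W_{nij}/n}\;Z_{ij},
\end{equation}
where $\phi$ acts coordinatewise and $(W_{nij})$ is the weight matrix of a directed graph. The graphs converge to a limit $W$ on $I^2$, $I=[0,1]$. Let $\zeta$ be the spectral radius of
\[
\cW[v]=\int_I W(\cdot,\xi')v(\xi')\,d\xi',\qquad v\in L^2(I),
\]
and set
\begin{equation}\label{gc}
g_c=\zeta^{-1/2}.
\end{equation}
The onset of chaos at \eqref{gc} was predicted in \cite{ASS,ARVS}. Let $U_n(T)=\partial x(T)/\partial x(0)$, and write $s_1\ge\dots\ge s_n$ for the singular values of a matrix. The Lyapunov exponents on $[0,T]$ are
\[
\lambda_{ni}(T)=T^{-1}\log s_i(U_n(T)),\qquad i\in[n].
\]
The mean field equation defines a deterministic growth rate $\lambda(T)$, and we show that $\liminf_{T\to\infty}\lambda(T)>0$ exactly when $g>g_c$. Our main result, Theorem~\ref{thm.main}, states that for $g>g_c$ and each $T\ge1$, with probability tending to one as $n\to\infty$,
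\begin{equation}\label{main}
\lambda(T)-C\Big(\frac in+\frac1{\sqrt T}\Big)\le\lambda_{ni}(T)\le\lambda(T)+\frac{\log(2n/i)}{2T}
\qquad\text{for all } i\in[n].
\end{equation}
The constant $C$ does not depend on $T$. Hence at least $cn$ exponents exceed $c$, with the same $c>0$ for all large $T$. The case $W\equiv1$ proves the conjecture in the order of limits used in the SCS theory.

Our starting point is the method of Chiba and Medvedev \cite{CM} for the Kuramoto model on graphs. They make the position of a node in the graph limit an additional, motionless coordinate of the mean field limit, and reduce linear stability to the spectrum of $\cW$. We apply this idea to two-time covariances in Sections~\ref{sec.MF} and~\ref{sec.stab}. It yields \eqref{gc} and, combined with the comparison of two copies of the network that goes back to \cite{SCS}, estimates that are uniform in time. Section~\ref{sec.approx} replaces the linearized network by one with finitely many types of nodes. In Section~\ref{sec.spec} we pass from one growth rate to order $n$ exponents. A matrix inequality shows that a random perturbation fails to grow only with probability $e^{-cnT}$, and this forces volumes to grow at a rate proportional to $n$. Section~\ref{sec.ex} gives examples, and Section~\ref{sec.disc} discusses the scope of the result.

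\section{The mean field limit}\label{sec.MF}

Let $W$ be measurable, not necessarily symmetric, and suppose
\begin{equation}\label{W}
0<w_-\le W\le w_+,\qquad 0\le W_{nij}\le w_+ .
\end{equation}
Put $I_{ni}=((i-1)/n,i/n]$, and let $\cW_n$ be the operator whose kernel equals $W_{nij}$ on $I_{ni}\times I_{nj}$. We assume
\begin{equation}\label{conv}
\|\cW_n-\cW\|_{L^2\to L^2}\to0 .
\end{equation}
Under \eqref{W} this is equivalent to convergence in the cut norm. By Jentzsch's theorem, $\zeta>0$ and $\cW^*\psi=\zeta\psi$ for a positive function $\psi$. By \eqref{W}, $\psi$ is bounded above and away from zero.

\begin{ex}\label{ex.graphs}
Condition \eqref{conv} holds if $W_{nij}$ is the mean of $W$ over $I_{ni}\times I_{nj}$. If $w_+=1$, it holds almost surely when the $W_{nij}$ are independent Bernoulli variables with these means. In that case we condition on the graphs. In both cases one may set $W_{nii}=0$.
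\end{ex}

The function $\phi\in C^3(\R)$ is odd and bounded together with its first three derivatives, and
\[
\phi'(0)=1,\qquad \phi'>0,\qquad \phi''<0\ \text{ on }(0,\infty).
\]
These conditions hold for $\tanh$. The initial values $x_i(0)$ are independent $N(0,q_0)$ variables, $q_0>0$, independent of $Z$.

Positive constants $c,C$ depend only on $g,W,w_\pm,\phi,q_0$ and may change from line to line. Constants $C_T$ may also depend on $T$. We write $A\asymp B$ for $cB\le A\le CB$, and w.h.p.\ for ``with probability tending to one as $n\to\infty$''. A matrix with independent centered Gaussian entries of variance at most $C/n$ has bounded operator norm w.h.p.\ \cite[Theorem~4.4.5]{Ver}. In particular, $\|J\|\le C$ w.h.p.

A \emph{kernel} is a locally bounded measurable function $X(t,s,\xi)$ of $t,s\ge0$ and $\xi\in I$. It is a \emph{covariance} if it is positive semidefinite in $(t,s)$ for each $\xi$. We write $X\preceq Y$ if $Y-X$ is a covariance, and use the same sign for matrices. The sign $\le$ and products of kernels are pointwise. By Schur's theorem, products of covariances are covariances. Define
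\begin{gather*}
\bar X(t)=\int_IX(t,t,\xi)\,d\xi,\qquad
e_{u,v}(t,s)=e^{-(t-u)-(s-v)}\mathbf 1_{\{t\ge u,\ s\ge v\}},\qquad e_u=e_{u,u},\\
\cK[X](t,s,\cdot)=g^2\int_0^t\!\!\int_0^s e_{u,v}(t,s)\,\cW[X(u,v,\cdot)]\,dv\,du .
\end{gather*}
The operator $\cK$ preserves both orders.

The mean field equation for the covariance of the state at position $\xi$ is
\begin{equation}\label{MF}
\Delta=q_0e_0+\cK[f(\Delta)].
\end{equation}
Here $f(z)=f(z;t,s,\xi)=\E\phi(X)\phi(Y)$, where $(X,Y)$ is a centered Gaussian pair with variances $\Delta(t,t,\xi)$, $\Delta(s,s,\xi)$ and covariance $z$. Gaussian integration by parts gives Price's formula
\begin{equation}\label{Price}
f^{(j)}(z)=\E\phi^{(j)}(X)\phi^{(j)}(Y),\qquad j\le3 .
\end{equation}
It also shows that $f$ and $f'$ are Lipschitz functions of the covariance matrix of $(X,Y)$. Note that $f(0)=0$ and $0<f'\le1$. Picard iteration therefore gives a unique covariance $\Delta$ solving \eqref{MF}, and $0<\Delta\le C$ because $\phi$ is bounded.

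We justify \eqref{MF} through the Euler scheme. Fix $T$ and an integer $M>T$, put $h=T/M$, and let
\[
x^{k+1}=(1-h)x^k+hJ\phi(x^k),\qquad x^0=x(0).
\]
The Euler version of $e_{jh,j'h}(kh,lh)$ is $(1-h)^{k-j+l-j'}\mathbf 1_{\{k\ge j,\,l\ge j'\}}$, and that of $\cK[X](kh,lh,\cdot)$ is
\[
g^2h^2\sum_{j<k,\ j'<l}(1-h)^{k-j+l-j'-2}\,\cW[X(j,j',\cdot)].
\]
Let $\Delta^M(k,l,\xi)$ solve the Euler version of \eqref{MF}. By Gronwall's inequality,
\begin{equation}\label{Euler}
|\Delta^M(k,l,\xi)-\Delta(kh,lh,\xi)|\le C_Th,\qquad
\max_{|t-kh|\le h}|x(t)-x^k|\le C_Th\sqrt n\quad\text{w.h.p.}
\end{equation}

The following lemma is a form of Bolthausen's conditioning argument \cite{Bol}. We write $\|\cdot\|_F$ for the Frobenius norm.

\begin{lem}\label{lem.cond}
Let $n\ge M$ and $J_{ij}=\sigma_{ij}Z_{ij}$ with $0\le\sigma_{ij}\le C/\sqrt n$. Let the $\sigma$-algebra $\mathcal F$ be independent of $Z$. Suppose that $y^k\in\R^n$, $0\le k<M$, is determined by $\mathcal F$ and $Jy^0,\dots,Jy^{k-1}$. Then
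\[
\big((Jy^k)_i\big)_{k<M}=L_iz_i,\qquad
L_iL_i^\top=Q_i:=\Big(\sum_j\sigma_{ij}^2y_j^ky_j^l\Big)_{k,l<M},
\]
where the $z_i$ are independent standard Gaussian vectors, independent of $\mathcal F$. The matrices $L_i$ are lower triangular with nonnegative diagonal, and they coincide for equal rows of $\sigma$. Moreover, there is a copy $\tilde J$ of $J$, independent of $\mathcal F$ and of all $y^k,Jy^k$, with $\E\|J-\tilde J\|_F^2\le CM$.
\end{lem}

\begin{proof}
Apply the Gram--Schmidt process to the vectors $(\sigma_{ij}y_j^k)_j$, $k<M$. Whenever one of them lies in the current span, add a new orthogonal unit vector by a fixed rule. This gives orthonormal vectors $o_i^k$ and the matrix of coefficients $L_i$. Put $z_i^k=\langle Z_i,o_i^k\rangle$, where $Z_i$ is the $i$th row of $Z$.

Condition on $\mathcal F$ and on all $z_j^l$ with $l<k$. By induction on $k$, the vectors $o_i^k$ are then known, and the projections of the rows $Z_i$ on $\{o_i^0,\dots,o_i^{k-1}\}^\perp$ are independent standard Gaussian vectors in these subspaces. This proves the first statement. For the last one, replace $Z_i$ by $Z_i+\sum_k(\tilde z_i^k-z_i^k)o_i^k$, with new independent standard Gaussian variables $\tilde z_i^k$.
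\end{proof}

As in \cite{CM}, we include the position $i/n$ in the empirical measure.

\begin{thm}\label{thm.MF}
As $n\to\infty$, the empirical measure of the points $(i/n,x_i^0,\dots,x_i^M)$ converges weakly, in probability, to the law of $(\xi,X^0,\dots,X^M)$. Here $\xi$ is uniform on $I$ and, given $\xi$, the vector $(X^k)$ is centered, Gaussian, and nondegenerate, with covariance $\Delta^M(\cdot,\cdot,\xi)$.
\end{thm}

\begin{proof}
Use Lemma~\ref{lem.cond} with $y^k=\phi(x^k)$. The statement is clear at step $0$. Suppose it holds up to step $k$. For $j,l\le k$, the bounded step functions $\xi\mapsto y^j_{\lceil n\xi\rceil}y^l_{\lceil n\xi\rceil}$ then converge weakly in $L^2(I)$ to $F_{jl}(\xi)=\E[\phi(X^j)\phi(X^l)\mid\xi]$. All limits here are in probability. By \eqref{conv} and compactness of $\cW$, the leading block of $Q_{\lceil n\xi\rceil}$ converges strongly in $L^2(I)$ to $Q(\xi)=g^2\cW[F](\xi)$.

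Since $(X^0,\dots,X^k)$ is nondegenerate, $F(\xi)$ and $Q(\xi)$ are positive definite. The Cholesky factorization is continuous at such matrices. So the leading block of $L_{\lceil n\xi\rceil}$ converges in $L^2(I)$ to the Cholesky factor of $Q(\xi)$. Approximate this factor in $L^2(I)$ by continuous functions and apply the law of large numbers to $(i/n,x_i^0,z_i)$. In the limit, given $\xi$, the inputs $(Jy^j)_i$, $j\le k$, have law $N(0,Q(\xi))$ and are independent of $X^0$. The vector $(X^0,\dots,X^{k+1})$ is an invertible linear function of $X^0$ and these inputs, and its covariance is $\Delta^M$.
\end{proof}

\section{Linear stability}\label{sec.stab}

\subsection{Linearization}

For a bounded kernel $m\ge0$, define
\begin{equation}\label{Gamma}
\Gamma^m_{u,v}=e_{u,v}+\cK[m\Gamma^m_{u,v}],\qquad
\Gamma_u^m=\Gamma^m_{u,u},\qquad \gamma^m(t,u)=\bar\Gamma^m_u(t).
\end{equation}
This Volterra equation is solved by its Neumann series. The terms are nonnegative and increase with $m$. The linearization of \eqref{MF}, with the variances in $f$ held fixed, corresponds to the covariance $\mu=f'(\Delta)$. We set
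\[
\lambda(T)=\frac1{2T}\log\gamma^\mu(T,0).
\]
In Section~\ref{sec.spec} we will see that $n^{-1}\|U_n(T)\|_F^2\to e^{2T\lambda(T)}$.

\begin{lem}\label{lem.pos}
Let $0\le m\le1$ and $u_0\le u\le t$.
\begin{enumerate}
\item[(a)] $\Gamma^m_{u_0}(u,u,\xi)\asymp\gamma^m(u,u_0)$, and $\Gamma^m_{u_0}\ge c\gamma^m(u,u_0)$ on $[u,u+1]^2\times I$.
\item[(b)] $\gamma^m(t,u_0)\ge c\,\gamma^m(t,u)\gamma^m(u,u_0)$.
\item[(c)] $|\log\gamma^m(t,u)|\le C(t-u)$, and for $|\delta|\le1$,
\[
|\log\gamma^{e^\delta m}(t,u)-\log\gamma^m(t,u)|\le C|\delta|(t-u).
\]
\item[(d)] If $X=\cK[mX+S]$ with $S\ge0$, then
\begin{equation}\label{Duh}
X(t,s,\xi)\asymp\int_0^t\!\!\int_0^s\Gamma^m_{u,v}(t,s,\xi)\int_IS(u,v,\xi')\,d\xi'\,dv\,du .
\end{equation}
In particular, for integers $k\ge1$,
\begin{equation}\label{sum}
\bar X(k)\ge c\sum_{j=0}^{k-1}\gamma^m(k,j+1)\inf_{[j,j+1]^2\times I}S .
\end{equation}
\end{enumerate}
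\end{lem}

\begin{proof}
(a) By \eqref{W}, the values of $\Gamma^m_{u_0}(t,s,\cdot)$ differ at most by the factor $w_+/w_-$. Also, $e^{t+s}\Gamma^m_{u_0}(t,s,\xi)$ is nondecreasing in $t$ and $s$.

(b) Let $X$ be the restriction of $\Gamma^m_{u_0}$ to $t,s\ge u$, extended by zero. Split both integrals in \eqref{Gamma} at $u$ and discard the two mixed terms. This gives $X\ge c\gamma^m(u,u_0)e_u+\cK[mX]$. Now iterate.

(c) The Neumann series is a power series in $e^\delta$ with nonnegative coefficients. So $\log\gamma^{e^\delta m}(t,u)$ is convex and nondecreasing in $\delta$. For $\delta\le2$ it lies between $-2(t-u)$ and $C(t-u)$, since the $k$th term of the series is at most $(C(t-u))^{2k}/k!^2$. Its slope for $\delta\le1$ is therefore at most $C(t-u)$.

(d) The kernel $\cK[S]$ is a superposition of the $e_{u,v}$, with coefficients comparable to $\int_IS(u,v,\xi')d\xi'$. The Neumann series preserves order and maps $e_{u,v}$ to $\Gamma^m_{u,v}$. This proves \eqref{Duh}. For \eqref{sum}, use $e_{u,v}\ge e^{-2}e_{j+1}$ for $u,v\in[j,j+1]$.
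\end{proof}

When $m$ is a covariance, (b) can be reversed at the price of a linear factor. The estimate is analogous to Haagerup's inequality \cite{Haa}.

\begin{lem}\label{lem.rev}
Let $m$ be a covariance with $0\le m\le1$. Then
\begin{align}
\Gamma^m_{u,v}(t,s,\xi)&\le C\sqrt{\gamma^m(t,u)\gamma^m(s,v)}, && u\le t,\ v\le s,\label{CS}\\
\gamma^m(t,u_0)&\le C(1+t-u)\,\gamma^m(t,u)\gamma^m(u,u_0), && u_0\le u\le t.\label{rev}
\end{align}
\end{lem}

\begin{proof}
By induction and Schur's theorem, each term of the Neumann series for $\Gamma^m_{u,v}(t,s,\xi)$ is a positive semidefinite function of the pairs $(u,t)$ and $(v,s)$. The Cauchy--Schwarz inequality and Lemma~\ref{lem.pos}(a) give \eqref{CS}.

For fixed $\xi$, the kernel $\Gamma^m_{u_0}$ is the covariance of the solution of $\dot z=-z+y$, $t\ge u_0$, where $z(u_0)$ is standard Gaussian and $y$ is an independent centered process with covariance $g^2\cW[m\Gamma^m_{u_0}]$. For $t\ge u$,
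\[
z(t)=e^{-(t-u)}z(u)+\int_u^te^{-(t-t')}y(t')\,dt'.
\]
Apply $(A+B)^2\le(1+\epsilon^{-1})A^2+e^\epsilon B^2$ to linear combinations of these identities. With $X$ as in the proof of (b), we get
\[
X\preceq C(1+\epsilon^{-1})\gamma^m(u,u_0)\,e_u+\cK[e^\epsilon mX].
\]
The map $X\mapsto\cK[e^\epsilon mX]$ preserves $\preceq$, and its iterates tend to zero. Hence
\[
X\preceq C(1+\epsilon^{-1})\gamma^m(u,u_0)\,\Gamma_u^{e^\epsilon m}.
\]
Evaluate this at $(t,t)$, take $\epsilon=(1+t-u)^{-1}$, and use Lemma~\ref{lem.pos}(c).
\end{proof}

\subsection{The transition point}

For a constant $m=\beta$, the Neumann series is a series in powers of $\cW$. Pairing it with $\psi$ reduces it to a scalar one:
\begin{equation}\label{scalar}
\gamma^\beta(u+L,u)\asymp\sum_{k\ge0}(\beta g^2\zeta)^k\Big(\frac{e^{-L}L^k}{k!}\Big)^2 .
\end{equation}

We need two properties of $f$. First, $f''(z)>0$ for $z>0$. Indeed, $\phi''$ is odd and negative on $(0,\infty)$, and for $x,y>0$ a positively correlated Gaussian pair gives more weight to $(x,y)$ than to $(x,-y)$. Second, expanding $\phi$ in Hermite polynomials gives
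\begin{equation}\label{Mehler}
f(z;t,s,\xi)=\sum_{k\text{ odd}}b_k(t,\xi)b_k(s,\xi)z^k
\end{equation}
with real coefficients $b_k$.

Keep $f$ as it is defined by the solution $\Delta$ of \eqref{MF}. For $r\in[0,1]$, let
\[
\Delta_r=rq_0e_0+\cK[f(\Delta_r)],\qquad Y_r=\Delta-\Delta_r,\qquad m_r=f(\Delta_r)/\Delta_r ,
\]
where $\Delta_0=0$ and $m_0=f'(0)$. The kernel $\Delta_r$ plays the role of the cross-covariance of two copies of the network whose initial data have correlation $r$. By \eqref{Mehler} and Schur's theorem, Picard iteration from zero preserves $0\preceq X\preceq\Delta$. It also preserves $0\le X\le\Delta$. Thus $\Delta_r$, $Y_r$, and $m_r$ are nonnegative covariances, continuous in $r$, and
\[
m_0\le m_r\le m_1\le\mu\le1,\qquad \Delta_r=rq_0\Gamma_0^{m_r},\qquad\Delta_1=\Delta .
\]

\begin{lem}\label{lem.active}
Let $g>g_c$. Then $\Delta(t,t,\xi)\asymp1$, and
\begin{equation}\label{harm}
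\gamma^{m_1}(t,u)\ge\frac c{1+t-u},\qquad m_1-m_r\ge c\,\Delta Y_r .
\end{equation}
\end{lem}

\begin{proof}
Fix $\beta<1$ with $\beta g^2\zeta>1$. The term $k=L$ shows that \eqref{scalar} tends to infinity along integers $L$. By Lemma~\ref{lem.pos}(b), we can fix $L$ so that $\bar\Delta(u+L)\ge\bar\Delta(u)$ whenever $m_1\ge\beta$ on $[u,u+L]^2\times I$.

This condition holds if $\bar\Delta(u)\le\epsilon$, for a small constant $\epsilon$. Indeed, by \eqref{rev} all variances on $[u,u+L]$ are then at most $C\epsilon$, and $m_1\ge f'(0)=\E\phi'(X)\E\phi'(Y)$ is close to $1$. In every case $\bar\Delta(t)\ge e^{-2(t-u)}\bar\Delta(u)$ for $t\ge u$. Hence $\bar\Delta(jL)\ge\min\{q_0,e^{-2L}\epsilon\}$ for all $j$, and $\bar\Delta\asymp1$. Now \eqref{rev} gives the first bound in \eqref{harm}.

By \eqref{Price}, $f''(0)=0$. Also $f'''(0)>0$, because $\E\phi'''(X)=\E[X\phi''(X)]/\E X^2<0$. So $f''(z)/z$ extends to a positive continuous function of $z\ge0$ and the two variances. These variables range over a compact set, and therefore $f''(z)\ge cz$. Since $f(z)/z=\int_0^1f'(\tau z)\,d\tau$, we obtain $m_1-m_r\ge c(\Delta^2-\Delta_r^2)\ge c\Delta Y_r$.
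\end{proof}

The next two lemmas both rest on the divergence of the harmonic series.

\begin{lem}\label{lem.sep}
Let $g>g_c$. There is $c_*>0$ such that for $r\in[0,1)$ and $u\le t$,
\begin{equation}\label{sep}
\bar Y_r(t)\ge c\min\{1,e^{c_*(t-u)}\bar Y_r(u)\},\qquad
\gamma^\mu(t,0)\ge ce^{c_*(t-u)}\gamma^\mu(u,0).
\end{equation}
\end{lem}

\begin{proof}
We have
\[
Y_r=(1-r)q_0e_0+\cK[m_1Y_r+(m_1-m_r)\Delta_r].
\]
Equivalently, $Y_r=(1-r)q_0\Gamma_0^{\tilde m}$, where $\tilde m=(f(\Delta)-f(\Delta_r))/Y_r\in[m_1,1]$. Put $y_j=\bar Y_r(j)$. Lemma~\ref{lem.pos}(a),(b), \eqref{sum}, and \eqref{harm} give
\begin{equation}\label{renewal}
y_k\ge\frac{c\,y_j}{1+k-j}\quad(j\le k),\qquad
y_k\ge c\sum_{j<k}\frac{y_j\,(\bar\Delta(j)-y_j)}{k-j}.
\end{equation}
Let $2c_0=\inf\bar\Delta$, and choose $L$ with $cc_0\sum_{l=1}^Ll^{-1}\ge2$. For $k\ge L$, use the first inequality if $y_j>c_0$ for some $j\in[k-L,k)$, and the second otherwise. This yields
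\[
y_k\ge\min\Big\{c_1,\ 2\min_{k-L\le j<k}y_j\Big\}
\]
with a constant $c_1>0$. For any $j_0$ we also have $y_j\ge cy_{j_0}$ when $j_0\le j<j_0+L$. By induction,
\[
y_k\ge\min\{c_1,\ c\,2^{\lfloor(k-j_0)/L\rfloor}y_{j_0}\},\qquad k\ge j_0.
\]
Lemma~\ref{lem.pos}(a) extends this to real times and proves the first bound. Divide it by $(1-r)q_0$ and let $r\to1$. Since $\tilde m\to\mu$, the second bound follows.
\end{proof}

\begin{thm}\label{thm.gc}
If $g\le g_c$, then $\lambda(T)\le g/g_c-1+C/T$. If $g>g_c$, then $\lambda(T)\ge c-C/T$.
\end{thm}

\begin{proof}
Since $\mu\le1$, \eqref{scalar} gives $\gamma^\mu(T,0)\le Ce^{2(g\sqrt\zeta-1)T}$. The second statement is \eqref{sep} with $u=0$.
\end{proof}

\subsection{Decay of correlations}

\begin{lem}\label{lem.decay}
Let $g>g_c$. Then $\gamma^{m_0}(t,u)\le Ce^{-c(t-u)}$ and $\Delta(t,s,\xi)\le Ce^{-c|t-s|}$.
\end{lem}

\begin{proof}
Suppose $\bar Y_r\ge c_2>0$ on $[u,\infty)$, and let $u_0\le u$. We claim that
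\begin{equation}\label{Datko}
\gamma^{m_r}(t,u_0)\le Ce^{-c(t-u)}\gamma^{m_r}(u,u_0),\qquad t\ge u,
\end{equation}
with constants that may depend on $c_2$. The argument follows the pattern of Datko's theorem \cite{Dat}. Write
\[
\Delta=q_0e_0+\cK[m_r\Delta+(m_1-m_r)\Delta].
\]
Since $\Delta$ is bounded, \eqref{sum} and \eqref{harm} give $\sum_{j=k-L}^{k-1}\gamma^{m_r}(k,j)\le C$ for integers $k\ge u+L+1$, with $C$ independent of $L$. By \eqref{rev},
\[
\gamma^{m_r}(k,u_0)\sum_{l=1}^L\frac1{1+l}\le C\max_{k-L\le j<k}\gamma^{m_r}(j,u_0).
\]
Fix $L$ so that the sum exceeds $2C$ and iterate. The first $L+2$ units of time and noninteger $t$ are covered by \eqref{rev} and Lemma~\ref{lem.pos}(c). This proves \eqref{Datko}.

Taking $r=0$ and $u_0=u$ gives the first assertion. For the second, let $t>s$. Since $Y_0=\Delta$ and $Y_1=0$, we can choose $r$ with
\[
\bar Y_r(s)=e^{-c_*(t-s)/2}\bar\Delta(s).
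\]
By \eqref{sep}, $\bar Y_r\ge c_2$ on $[(t+s)/2,\infty)$, with $c_2$ independent of $t,s$. Then \eqref{Datko} with $u_0=0$ gives $\bar\Delta_r(t)\le Ce^{-c(t-s)}$. Both $\Delta_r$ and $Y_r$ are bounded covariances, so
\[
\Delta(t,s,\xi)=\Delta_r(t,s,\xi)+Y_r(t,s,\xi)\le C\bar\Delta_r(t)^{1/2}+C\bar Y_r(s)^{1/2}\le Ce^{-c(t-s)} .\qedhere
\]
\end{proof}

We now transfer this decay to the linearized equation, forward and backward in time.

\begin{lem}\label{lem.loc}
Let $g>g_c$. There is $\delta_0\in(0,1]$ with the following property. For $\delta\in[0,\delta_0]$ put $\theta=e^{-\delta}$ and $a(t)=\gamma^{\theta\mu}(t,0)^{1/2}$. Then $a(u)\le Ca(t)$ for $u\le t$, and for $u,v\le T$,
\begin{equation}\label{loc}
\Gamma_0^{\theta\mu}(u,v,\xi)\le Ce^{-c|u-v|}a(u)a(v),\qquad
\Gamma^{\theta\mu}_{u,v}(T,T,\xi)\le Ce^{-c|u-v|}\frac{a(T)^2}{a(u)a(v)} .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{sep} and \eqref{rev}, $\gamma^\mu(t,u)\ge ce^{c_*(t-u)/2}$. By Lemma~\ref{lem.pos}(c), $\gamma^{\theta\mu}(t,u)\ge c$ if $\delta_0$ is small. Lemma~\ref{lem.pos}(b) now gives
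\[
c\le\gamma^{\theta\mu}(t,u)\le Ca(t)^2/a(u)^2 .
\]
This proves $a(u)\le Ca(t)$. Together with \eqref{CS}, it proves \eqref{loc} without the exponential factors.

Let $\Gamma'=\Gamma^{\theta\mu}_{u,v}$ and $\Gamma=\Gamma^{\theta m_0}_{u,v}$. By Lemma~\ref{lem.decay}, \eqref{CS}, and the bound $f''\le C$,
\[
\Gamma(t,s,\xi)\le Ce^{-c(t-u)-c(s-v)},\qquad 0\le(\mu-m_0)(t,s,\xi)\le Ce^{-c|t-s|}.
\]
The difference $X=\Gamma'-\Gamma$ satisfies
\[
X=\cK[\theta m_0X+\theta(\mu-m_0)\Gamma']=\cK[\theta\mu X+\theta(\mu-m_0)\Gamma].
\]
Apply \eqref{Duh} to the first equation, started at $(0,0)$, and to the second, started at $(u,v)$:
\begin{align*}
\Gamma_0^{\theta\mu}(u,v,\xi)&\le Ce^{-c(u+v)}
+C\int_0^u\!\!\int_0^v e^{-c(u-u'+v-v'+|u'-v'|)}a(u')a(v')\,dv'du',\\
\Gamma_{u,v}^{\theta\mu}(T,T,\xi)&\le Ce^{-c(2T-u-v)}
+C\int_u^T\!\!\int_v^T e^{-c(u'-u+v'-v+|u'-v'|)}\frac{a(T)^2}{a(u')a(v')}\,dv'du'.
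\end{align*}
In both integrals we may replace $a(u')a(v')$ by $a(u)a(v)$ at the cost of a constant. The sum in each exponent is at least $|u-v|$. Half of it gives the required decay, and the other half bounds the integral. The first terms are also bounded as in \eqref{loc}, since $c\le a(u),a(v)\le Ca(T)$.
\end{proof}

\section{Approximation}\label{sec.approx}

The matrix $U_n$ solves $\dot U=(-\Id+J\diag\phi'(x))U$, where $x$ depends on $J$. In this section we remove that dependence and reduce the network to finitely many types of nodes.

Fix $T$, $M$, and an integer $N$. Divide $I$ into $N$ equal intervals. The \emph{type} $\alpha=\alpha(i)$ of node $i$ consists of the interval $I_\alpha$ containing $i/n$ and the vector $d_\alpha\in(0,1]^M$ obtained by rounding the numbers $\phi'(x_i^k)$, $k<M$, up to multiples of $1/N$. Let $n_\alpha$ be the number of nodes of type $\alpha$, and let $p_\alpha=n_\alpha/n$. By Theorem~\ref{thm.MF}, each $p_\alpha$ converges in probability. The limit is positive, since $(X^k)$ is nondegenerate and $\phi'$ decreases strictly from $1$ to $0$ on $[0,\infty)$.

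Let $W_{\alpha\beta}$ be the mean of $W$ over $I_\alpha\times I_\beta$. Let $J'$ have independent centered Gaussian entries with variances $g^2W_{\alpha(i)\alpha(j)}/n$. These variances are deterministic, and we take $J'$ independent of everything else. Define
\[
D^k=\diag(d^k_{\alpha(i)})_{i\in[n]},\qquad
V_n=\big((1-h)\Id+hJ'D^{M-1}\big)\cdots\big((1-h)\Id+hJ'D^0\big).
\]
Below, ``for large $M,N$'' means for all $M\ge M_0$ and $N\ge N_0(M)$. The thresholds may depend on $T$ and on the other fixed parameters.

\begin{lem}\label{lem.approx}
Let $F$ be continuous on $[0,\infty)$ and let $\epsilon>0$. For large $M,N$, w.h.p.
\[
\Big|\frac1n\sum_iF(s_i(U_n(T)))-\frac1n\sum_iF(s_i(V_n))\Big|\le\epsilon .
\]
\end{lem}

\begin{proof}
Take $\tilde J$ from Lemma~\ref{lem.cond}, applied with $y^k=\phi(x^k)$. It is independent of the types. Define $\tilde V_n$ as $V_n$, with $\tilde J$ in place of $J'$. W.h.p.\ all three matrices $U_n(T),\tilde V_n,V_n$ have norm at most $e^{CT}$. By \eqref{Euler} and Gronwall's inequality, w.h.p.
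\[
\|U_n(T)-\tilde V_n\|_F\le C_T\big((h+N^{-1})\sqrt n+\|J-\tilde J\|_F\big).
\]
The last term is $o(\sqrt n)$ in probability. By Mirsky's inequality $\sum_i(s_i(A)-s_i(B))^2\le\|A-B\|_F^2$ (see \cite{Bha}) and uniform continuity of $F$ on $[0,e^{CT}]$, it remains to compare $\tilde V_n$ with $V_n$. By the Weierstrass theorem we may assume that $F$ is a polynomial in $s^2$.

Condition on the types. We must compare normalized traces of finitely many words in $\tilde J,\tilde J^\top,D^k$ with those of the same words in $J',J'^\top,D^k$. We use Wick's formula, as in \cite{Shl}. Each pairing of $2j$ Gaussian factors defines a connected graph with $j$ edges. Its contribution to the expectation is $n^{-j-1}$ times a sum over labelings of the vertices by $[n]$. The summand is a product of edge weights and bounded vertex weights.

This contribution is $O(1/n)$ unless the graph is a tree. For a tree, change the weights $W_{nil}$ to $W_{\alpha(i)\alpha(l)}$ on one edge at a time. Removing that edge disconnects the tree, so the change is a bilinear form evaluated at two bounded vectors. It is bounded by a constant, independent of $n$ and $N$, times the norm of the difference of the two kernel operators. By \eqref{conv}, this norm tends to zero as $n\to\infty$ and then $N\to\infty$.

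Finally, the variance of a normalized trace involves only pairings that connect two copies of the word. The graph is again connected and the prefactor is $n^{-j-2}$, so the variance is $O(1/n)$.
\end{proof}

\section{The Lyapunov spectrum}\label{sec.spec}

\subsection{A random perturbation}

Condition on the types, and assume $n_\alpha>M$ for all $\alpha$. Let $v^0$ be an independent standard Gaussian vector in $\R^n$, and let $v^{k+1}=(1-h)v^k+hJ'D^kv^k$. Thus $v^M=V_nv^0$. Collect the inputs of node $i$ in the vector $\omega_i\in\R^{M+1}$ with coordinates
\[
\omega_i^0=v_i^0,\qquad \omega_i^{k+1}=h(J'D^kv^k)_i .
\]
Then $v_i^k=\rho_k^\top\omega_i$, where $\rho_k=((1-h)^{k-j}\mathbf 1_{\{j\le k\}})_{j=0}^M$.

Let $A_\alpha$ be the square matrix whose row $0$ vanishes and whose row $k+1$ is $hd_\alpha^k\rho_k^\top$. It is strictly lower triangular with positive subdiagonal. For families $X=(X_\alpha)$, $B=(B_\alpha)$ of matrices of size $M+1$, define
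\begin{gather*}
\Phi(X)_\alpha=g^2\sum_\beta W_{\alpha\beta}\,p_\beta A_\beta X_\beta A_\beta^\top,\\
\ell(X)=\sum_\alpha p_\alpha\rho_M^\top X_\alpha\rho_M,\qquad
\langle B,X\rangle=\sum_\alpha p_\alpha\Tr(B_\alpha^\top X_\alpha).
\end{gather*}
The map $\Phi$ is nilpotent. It preserves positive semidefiniteness and nonnegativity of entries. Let $E_{kl}$ be the constant family of matrix units, and let $E=E_{00}$. Put
\[
\hat\Sigma_\alpha=\frac1{n_\alpha}\sum_{\alpha(i)=\alpha}\omega_i\omega_i^\top,\qquad
\Sigma=E+\Phi(\hat\Sigma).
\]
Then $n^{-1}|V_nv^0|^2=\ell(\hat\Sigma)$. Lemma~\ref{lem.cond}, applied to $J'$ and $y^k=hD^kv^k$, gives
\begin{equation}\label{Wish}
\hat\Sigma_\alpha=L_\alpha S_\alpha L_\alpha^\top,\qquad \Sigma_\alpha=L_\alpha L_\alpha^\top,
\end{equation}
with lower triangular $L_\alpha$. Here $S_\alpha$ is the sample second moment matrix of the $n_\alpha$ standard Gaussian vectors $(v_i^0,z_i)$ of type $\alpha$. Thus the $S_\alpha$ are independent normalized Wishart matrices.

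Almost surely, all matrices $\Sigma_\alpha,\hat\Sigma_\alpha$ are positive definite. Indeed, if the leading $k\times k$ blocks of $\hat\Sigma$ are positive definite, then so are the leading $(k+1)\times(k+1)$ blocks of $\Sigma$, by the form of $A_\beta$. By \eqref{Wish}, the same then holds for $\hat\Sigma$.

For $\theta>0$, define the reference family $R$ and the dual family $B$ by
\begin{equation}\label{RB}
R=\theta(E+\Phi(R)),\qquad
\langle B,X\rangle=\frac{\ell\big((1-\theta\Phi)^{-1}X\big)}{\ell(R)}\quad\text{for all }X.
\end{equation}
The same induction shows that the $R_\alpha$ are positive definite. The $B_\alpha$ are positive semidefinite, and both families have nonnegative entries. Set
\[
\kappa=\max_\alpha\|R_\alpha^{1/2}B_\alpha R_\alpha^{1/2}\|,\qquad
H=\sum_\alpha p_\alpha\Tr(S_\alpha-\Id-\log S_\alpha).
\]
The next lemma is the main step of the proof. It shows that slow growth of $v^k$ requires a large value of $H$.

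\begin{lem}\label{lem.key}
For $\theta\in(0,1)$, almost surely
\[
\log\ell(\hat\Sigma)\ge\log\ell(R)-\frac{\kappa}{1-\theta}\,H .
\]
\end{lem}

\begin{proof}
The logarithm is operator monotone and operator concave \cite{Bha}. By Jensen's operator inequality \cite{HP}, if the $Y_j$ are positive definite and $\sum_jC_jC_j^\top=\Id$, then
\begin{equation}\label{Jensen}
\log\sum_jC_jY_jC_j^\top\succeq\sum_jC_j(\log Y_j)C_j^\top .
\end{equation}
For a positive definite family $X$, consider the relative operator entropy \cite{FK}
\[
\Lambda(X)_\alpha=R_\alpha^{1/2}\log\big(R_\alpha^{-1/2}X_\alpha R_\alpha^{-1/2}\big)R_\alpha^{1/2}.
\]
Fix $\alpha$ and apply \eqref{Jensen} to
\begin{align*}
Y_0&=\Id, & C_0&=\sqrt\theta\,R_\alpha^{-1/2}E,\\
Y_\beta&=R_\beta^{-1/2}\hat\Sigma_\beta R_\beta^{-1/2}, &
C_\beta&=g\sqrt{\theta W_{\alpha\beta}p_\beta}\;R_\alpha^{-1/2}A_\beta R_\beta^{1/2}.
\end{align*}
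The normalization holds by \eqref{RB}. We obtain $\Lambda(\theta\Sigma)\succeq\theta\Phi(\Lambda(\hat\Sigma))$.

Next, $\ell(\hat\Sigma)/\ell(R)=\sum_\alpha u_\alpha^\top Y_\alpha u_\alpha$, where $u_\alpha=(p_\alpha/\ell(R))^{1/2}R_\alpha^{1/2}\rho_M$ and $\sum_\alpha|u_\alpha|^2=1$. The scalar Jensen inequality and \eqref{RB} give
\begin{equation}\label{chain}
\log\frac{\ell(\hat\Sigma)}{\ell(R)}\ge\frac{\ell(\Lambda(\hat\Sigma))}{\ell(R)}
=\big\langle B,(1-\theta\Phi)\Lambda(\hat\Sigma)\big\rangle
\ge\big\langle B,\Lambda(\hat\Sigma)-\Lambda(\theta\Sigma)\big\rangle .
\end{equation}
Let $\Sigma'_\alpha=L_\alpha\min(S_\alpha,\theta)L_\alpha^\top$, where the minimum is applied to the eigenvalues. Then $\Sigma'\preceq\hat\Sigma$ and $\Sigma'\preceq\theta\Sigma$. By operator monotonicity, $\Lambda(\hat\Sigma)\succeq\Lambda(\Sigma')$ and $\Lambda(\theta\Sigma)-\Lambda(\Sigma')\succeq0$. So the right-hand side of \eqref{chain} is at least
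\[
-\big\langle B,\Lambda(\theta\Sigma)-\Lambda(\Sigma')\big\rangle
\ge-\kappa\sum_\alpha p_\alpha\log\frac{\det(\theta\Sigma_\alpha)}{\det\Sigma'_\alpha}
=-\kappa\sum_\alpha p_\alpha\Tr\log_+(\theta S_\alpha^{-1}).
\]
It remains to use $s-1-\log s\ge(1-\theta)\log_+(\theta/s)$ for $s>0$.
\end{proof}

\subsection{Uniform bounds}

Lemma~\ref{lem.key} is useful only if $\kappa$ stays bounded as $T$ and $M$ grow. To prove this, we identify $R$ and $B$ with the kernels of Section~\ref{sec.stab}.

Let $X=(1-\theta\Phi)^{-1}E_{jj'}$. The matrix $X_\alpha$ depends on $\alpha$ only through $I_\alpha$. As $n\to\infty$, the numbers $\rho_k^\top X_\alpha\rho_l$ converge to the solution of the Euler version of \eqref{Gamma}, started at $(jh,j'h)$, with two modifications. The function $W$ is replaced by its means $W_{\alpha\beta}$, and $m(k,l,\cdot)$ is $\theta$ times the limiting mean of $d^kd^l$ over each interval. As $N\to\infty$, these bounded coefficients converge in $L^2$ to $W$ and $\theta\E[\phi'(X^k)\phi'(X^l)\mid\xi]$. By \eqref{Euler}, the last expectation is within $C_Th$ of $\mu(kh,lh,\xi)$. Convergence of the Euler scheme now gives
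\begin{equation}\label{ident}
\max_{j\le k,\ j'\le l}\Big|\sum_\alpha p_\alpha\rho_k^\top\big((1-\theta\Phi)^{-1}E_{jj'}\big)_\alpha\rho_l
-\int_I\Gamma^{\theta\mu}_{jh,j'h}(kh,lh,\xi)\,d\xi\Big|\to0
\end{equation}
in probability, as $n$, then $N$, then $M$ tend to infinity with $T,\theta$ fixed. In particular, $\ell(R)\to\theta\gamma^{\theta\mu}(T,0)$.

\begin{lem}\label{lem.kappa}
Let $g>g_c$, $T\ge1$, $\delta\in(0,\delta_0]$, and $\theta=e^{-\delta}$. For large $M,N$, w.h.p.
\[
\ell(R)\ge c\,e^{2T\lambda(T)-C\delta T},\qquad\kappa\le C .
\]
\end{lem}

\begin{proof}
The first bound follows from \eqref{ident} and Lemma~\ref{lem.pos}(c). Put $a_k=a(kh)$ and $\bar B=\sum_\alpha p_\alpha B_\alpha$. For fixed $T$, the right-hand sides in \eqref{loc} are bounded away from zero. The errors in \eqref{ident} can therefore be absorbed by doubling the constants. Using also \eqref{RB} and $a_{k-1}\le Ca_k$, we get
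\begin{equation}\label{entries}
0\le(R_\alpha-\theta E)_{kl}\le Ch^2e^{-ch|k-l|}a_ka_l,\qquad
0\le\bar B_{kl}\le\frac{Ce^{-ch|k-l|}}{a_ka_l}.
\end{equation}
By \eqref{RB},
\[
B_\beta=\frac{\rho_M\rho_M^\top}{\ell(R)}+\theta g^2A_\beta^\top\Big(\sum_\alpha p_\alpha W_{\alpha\beta}B_\alpha\Big)A_\beta .
\]
This depends on $\beta$ only through $W_{\alpha\beta}\asymp1$ and the products $d_\beta^kd_\beta^l\le1$. The averages $\sum_\beta p_\beta d_\beta^kd_\beta^l$ are at least $c$, since $\mu\ge m_0\ge c$. Hence $B_\beta\le C\bar B$ entrywise.

Let $P=\diag(a_k)$. Bounding the norms of symmetric matrices by their row sums, we find from \eqref{entries} that
\[
\|P^{-1}(R_\alpha-\theta E)P^{-1}\|\le Ch,\qquad\|PB_\alpha P\|\le C/h .
\]
Since $a_0=1$,
\[
\|R_\alpha^{1/2}B_\alpha R_\alpha^{1/2}\|=\|B_\alpha^{1/2}R_\alpha B_\alpha^{1/2}\|
\le\theta(B_\alpha)_{00}+Ch\cdot C/h\le C.\qedhere
\]
\end{proof}

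\subsection{Growth of volumes}

\begin{lem}\label{lem.det}
Let $g>g_c$. There is a constant $C_2$ such that for every $T\ge1$ and $\delta\in[T^{-1/2},\delta_0]$, w.h.p.
\[
\frac1n\sum_i\log\big(1+\eta\,s_i(U_n(T))^2\big)\ge\frac{\delta^2T}4,\qquad
\eta:=e^{-2T\lambda(T)+C_2\delta T}.
\]
\end{lem}

\begin{proof}
Fix large $M,N$. Condition on types for which the bounds of Lemma~\ref{lem.kappa} hold and every $p_\alpha$ is at least half its limit. Write $\mathcal H(S)=\Tr(S-\Id-\log S)\ge0$. The Wishart density of $S_\alpha$ is proportional to
\[
(\det S)^{-(M+2)/2}e^{-n_\alpha\mathcal H(S)/2}.
\]
Thus $\E e^{n_\alpha\mathcal H(S_\alpha)/4}$ is a ratio of two integrals. The numerator is finite for large $n_\alpha$ and decreases in $n_\alpha$. The denominator is at least $e^{-o(n)}$, because $\mathcal H(\Id)=0$. By independence, $\E e^{nH/4}\le e^{o(n)}$, and so
\[
\mathbb P(H>\delta^2T)\le e^{-n\delta^2T/4+o(n)}.
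\]
Suppose $H\le\delta^2T$. Since $1-\theta\ge\delta/2$ and $\delta T\ge1$, Lemmas~\ref{lem.key} and~\ref{lem.kappa} give
\[
n^{-1}|V_nv^0|^2\ge e^{2T\lambda(T)-C_1\delta T}
\]
with a constant $C_1$. Take $C_2=C_1+1$. Integration over the Gaussian vector $v^0$ yields
\[
\E\det(\Id+\eta V_n^\top V_n)^{-1/2}=\E e^{-\eta|V_nv^0|^2/2}
\le e^{-n\delta^2T/4+o(n)}+e^{-ne^{\delta T}/2}.
\]
The second term is negligible, since $e^{\delta T}\ge\delta^2T$. By Markov's inequality, w.h.p.
\[
n^{-1}\log\det(\Id+\eta V_n^\top V_n)\ge\delta^2T/3 .
\]
The number $\eta$ does not depend on $M,N$. We conclude by Lemma~\ref{lem.approx} with $F(s)=\log(1+\eta s^2)$.
\end{proof}

\begin{thm}\label{thm.main}
Under the assumptions of Section~\ref{sec.MF}, the following statements hold.
\begin{enumerate}
\item[(i)] For every $g>0$ and $T\ge1$, $n^{-1}\|U_n(T)\|_F^2\to e^{2T\lambda(T)}$ in probability, and w.h.p.
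\[
\lambda_{ni}(T)\le\lambda(T)+\frac{\log(2n/i)}{2T}\qquad\text{for all }i\in[n].
\]
\item[(ii)] For every $g>g_c$ there is $C$ such that for every $T\ge1$, w.h.p.
\[
\lambda_{ni}(T)\ge\lambda(T)-C\Big(\frac in+\frac1{\sqrt T}\Big)\qquad\text{for all }i\in[n].
\]
\end{enumerate}
\end{thm}

\begin{proof}
(i) For any $\epsilon\in(0,1)$, w.h.p.\ all eigenvalues of the $S_\alpha$ lie in $[1-\epsilon,1+\epsilon]$. By \eqref{Wish} and nilpotency of $\Phi$, the family $\hat\Sigma$ then lies between the families $R$ with $\theta=1\pm\epsilon$. So $n^{-1}|V_nv^0|^2$ differs by $o(1)$ in probability from $\ell(R)$ with $\theta=1$. Given $V_n$, its mean is $n^{-1}\|V_n\|_F^2$ and its variance is at most $2\|V_n\|^4/n$. The convergence now follows from \eqref{ident} and Lemma~\ref{lem.approx} with $F(s)=s^2$. Writing $s_j=s_j(U_n(T))$, we have w.h.p.
\begin{equation}\label{upper}
js_j^2\le\|U_n(T)\|_F^2\le2ne^{2T\lambda(T)}\qquad\text{for all }j.
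\end{equation}

(ii) Apply Lemma~\ref{lem.det} to the finitely many values $\delta=2^{-k}\delta_0$, $k\ge0$, that are at least $5T^{-1/2}$. If $\eta s_i^2\le1$, then \eqref{upper} gives
\[
\frac{\delta^2T}4\le\log2+\frac1n\sum_{j<i}\Big(C_2\delta T+\log\frac{3n}j\Big)\le3+C_2\delta T\,\frac in .
\]
This is impossible when $\delta\ge\delta_i:=\max\{5T^{-1/2},8C_2i/n\}$. For such $\delta$ we therefore have $\lambda_{ni}(T)>\lambda(T)-C_2\delta/2$. If $\delta_i\le\delta_0$, one of the chosen values of $\delta$ lies in $[\delta_i,2\delta_i]$, and the claim follows. If $\delta_i>\delta_0$, it holds after enlarging $C$, because $\lambda_{ni}(T)\ge-1-\|J\|$ and $\lambda(T)\le C$.
\end{proof}

Theorems~\ref{thm.gc} and~\ref{thm.main} together describe the transition to extensive chaos.

\begin{cor}\label{cor.ext}
If $g>g_c$, there are $c,T_0>0$ such that for every $T\ge T_0$, w.h.p.\ at least $cn$ of the exponents $\lambda_{ni}(T)$ exceed $c$. In particular, the sum of the positive exponents and the Kaplan--Yorke dimension on $[0,T]$ are of exact order $n$, with constants independent of $T$.

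If $g\le g_c$, then for every $\epsilon>0$ and $T\ge1$, w.h.p.\ at most $Ce^{-2\epsilon T}n$ exponents exceed $g/g_c-1+\epsilon$.
\end{cor}

\begin{rem}
Growth of $n^{-1}\|U_n(T)\|_F^2$ alone would not give the corollary. It could be carried by a fraction of the directions that vanishes as $T\to\infty$. Lemma~\ref{lem.det} excludes this.
\end{rem}

\section{Examples}\label{sec.ex}

\subsection{The complete graph and Erd\H os--R\'enyi graphs}

For $W\equiv1$ we have $\zeta=1$, so \eqref{SCS} is extensively chaotic for every $g>1$. Now keep each directed connection independently with probability $p\in(0,1)$. By Example~\ref{ex.graphs}, the limit is $W\equiv p$, and Corollary~\ref{cor.ext} holds with
\[
g_c=p^{-1/2}.
\]

\subsection{Small-world graphs}

Consider the directed version of the small-world graphs in \cite{CM}. Regard $I$ as a circle of unit length and fix $p,r\in(0,1/2)$. Let $W=1-p$ for points at distance at most $r$, and $W=p$ otherwise. The constant function is a positive eigenfunction of $\cW$. Hence
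\[
g_c=(2r+p-4pr)^{-1/2}.
\]

\subsection{Several cell types}

Suppose that the nodes form populations of relative sizes $\pi_1,\dots,\pi_K$, and that connections from population $b$ to population $a$ have variance $g^2w_{ab}/n$, with $w_{ab}>0$. Then $\zeta$ is the Perron eigenvalue of $(w_{ab}\pi_b)$. For two populations,
\[
\frac2{g_c^{2}}=w_{11}\pi_1+w_{22}\pi_2+\sqrt{(w_{11}\pi_1-w_{22}\pi_2)^2+4w_{12}w_{21}\pi_1\pi_2}.
\]
This confirms the transition point predicted in \cite{ASS}, and shows that the chaos beyond it is extensive.

\section{Discussion}\label{sec.disc}

We have shown that a large random neural network has a number of unstable directions proportional to its size as soon as $g^2\zeta>1$. The graph determines the transition point through a single eigenvalue, as it does for the Kuramoto model in \cite{CM}. Above this point, the proof uses only positivity and convexity properties of the mean field equation. It needs no explicit solution, and so it applies at every gain and to graphs without symmetry.

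The decay of correlations also affects the shape of the spectrum. For the constant Jacobian $-\Id+gZ/\sqrt n$, the circular law puts a fraction of order $\epsilon^{3/2}$ of the exponents within $\epsilon$ of the edge. By \eqref{main}, along a chaotic trajectory this fraction is at least of order $\epsilon$ for large $T$, as for products of independent matrices \cite{New}.

Our results concern the limit $n\to\infty$ followed by $T\to\infty$. They do not describe the exponents of a fixed finite network over infinite time. We have not proved that $\lambda(T)$ converges, nor the formulas for the full spectrum proposed in \cite{Cla,WD}. Lemmas~\ref{lem.active} and~\ref{lem.decay} exclude the constant and periodic solutions of the stationary mean field equation \cite{CS} as limits of $\Delta$, but we have not shown that $\Delta$ converges to the decaying one.

\end{document}
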